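\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Lay}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\thb}{t_{\mathrm{hb}}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\arm}{\mathsf a}

\title[The planar Swendsen--Wang exponent is at most $2/3$]{The dynamic critical exponent of the planar Swendsen--Wang algorithm is at most $2/3$}
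\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ising model can be described by its spins or by its FK bonds. The Swendsen--Wang algorithm passes back and forth between the two, and its relaxation time measures how well an observable of one description can be predicted from the other.

We prove that, at the critical temperature in a domain of size $L$ of the square lattice, this relaxation time is at most $L^{2/3+o(1)}$. Glauber dynamics needs at least order $L^{7/4}$ sweeps, so the algorithm reduces critical slowing down by a power of $L$. We also prove that on every planar graph with $n$ vertices the relaxation time is $O(n)$, uniformly over ferromagnetic couplings.

The proof uses Smirnov's fermionic observable before any expectation is taken. Its failure to be holomorphic in a given configuration is made of terms which the dynamics averages out, and every function of the bonds is a sum of such terms.

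We do not expect the exponent $2/3$ to be sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context.}
A critical planar Ising model can be recorded in several ways, and one would like to know how much each record says about the others. Two of them are the subject of this paper.
\begin{enumerate}
\item \emph{The spins $\sigma$.} In the scaling limit they give both a collection of interfaces and a magnetization field. Cahen, Garban and Sep\'ulveda \cite{CGS} recently showed that the interfaces determine the field.
\item \emph{The FK bonds $\omega$.} In the Edwards--Sokal coupling \cite{ES}, one obtains $\omega$ from $\sigma$ by independent percolation on the edges whose endpoints have equal spins, and $\sigma$ from $\omega$ by giving an independent sign to each cluster. In the scaling limit, the signed clusters determine the field \cite{CGN} and the interfaces \cite{MSW,KSL}.
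\end{enumerate}
The last section of \cite{CGS} singles out the conditional law of $\omega$ given $\sigma$ as the poorly understood link, and asks about its scaling limit. We study this link on the lattice, and ask a quantitative question instead: \emph{how close can a function of the bonds be to a function of the spins?} The answer is the number
\begin{equation}\label{e.trel}
\trel=\sup_{g=g(\omega)}\frac{\Var(g)}{\E[\Var(g\mid\sigma)]},
\end{equation}
where the supremum is over non-constant functions.

This is the relaxation time, or inverse spectral gap, of the Markov chain $\sigma\to\omega\to\sigma'$ of Swendsen and Wang \cite{SW}. The chain was designed to overcome the slowness of local dynamics at the critical point. Its efficiency there is measured by the dynamic critical exponent $z_{\mathrm{SW}}=\limsup_{L\to\infty}\log\trel/\log L$, for a box of side $L$.

\subsection{Main result.}
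Let $\thb$ denote the relaxation time of the heat-bath dynamics of the FK model, in which each edge is updated at rate one. Our estimates apply to it as well.

\begin{theorem}\label{t.main}
Consider the critical Ising model in a simply connected domain of $\Z^2$ of size $L$, with free or $+$ boundary conditions (see Section \ref{s.ES}). Then, uniformly in the domain,
\[
\max(\trel,\thb)\le L^{2/3+o(1)}\qquad\text{as }L\to\infty.
\]
In particular, $z_{\mathrm{SW}}\le 2/3$.
\end{theorem}

The first half of the proof uses only planarity, and gives a result of its own.

\begin{theorem}\label{t.planar}
There is an absolute constant $C$ such that, for the Ising model without external field on any finite planar graph with couplings $J_e\ge0$,
\[
\max(\trel,\thb)\le C\Big(1+\sum_e p_e(1-p_e)\Big),\qquad p_e=1-e^{-2J_e}.
\]
In particular, $\trel=O(n)$ on planar graphs with $n$ vertices, at all temperatures.
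\end{theorem}

Here is how these statements compare with earlier work.
\begin{enumerate}
\item \emph{Upper bounds on the critical lattice.} Lubetzky and Sly \cite{LS} proved a polynomial bound, with an unspecified exponent, for Glauber dynamics. Ullrich's comparison theorems \cite{U13,U14} transfer it to the Swendsen--Wang chain. See \cite{GL} for Potts models. To our knowledge, no earlier bound showed that the critical Swendsen--Wang chain is faster than a sweep of Glauber dynamics.
\item \emph{General graphs.} Guo and Jerrum \cite{GJ} proved mixing in time $O(n^4m^3)$ on every graph with $n$ vertices and $m$ edges, and Feng, Guo and Wang \cite{FGW} improved and extended this result. Sharp results are known at high temperature \cite{BCPSV}, with an external field \cite{CJMYZ}, and on the complete graph \cite{LNNP}.
\item \emph{Lower bounds.} The Li--Sokal inequality \cite{LiS} gives $\trel\ge c\log L$ on the critical lattice. Glauber dynamics, with each spin updated at rate one, has relaxation time at least $cL^{7/4}$ \cite{LS}, and its dynamic exponent is at least $2$ \cite{MaSW}.
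\item \emph{Simulations.} These have been read as $z_{\mathrm{SW}}\approx1/4$ \cite{CB}, and also as logarithmic growth \cite{HB}.
\end{enumerate}

\subsection{Strategy of proof.}
To bound \eqref{e.trel}, it is enough to find for each $g(\omega)$ a random variable $Z(\sigma,\omega)$ of small $L^2$ norm such that
\begin{equation}\label{e.Z}
\E[Z\mid\omega]=g-\E g,\qquad \E[Z\mid\sigma]=0.
\end{equation}
We construct $Z$ in three steps.
\begin{enumerate}
\item Smirnov's observable \cite{Smi} is the expectation of a sign carried by an FK loop, and it satisfies a linear relation at each edge. The sign itself violates this relation. We compute the error, and find that it is a combination of two local terms, each of the form required by \eqref{e.Z}. Its coefficients are known when the loop first reaches the edge.
\item We reveal $\omega$ loop by loop, and expand $g$ in martingale increments. A discrete Green formula writes each increment in terms of the errors met later on the same loop. The kernel in this formula is the martingale increment of the observable. Theorem \ref{t.planar} follows.
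\item At criticality, the observable has size $d^{-1/2}$ at distance $d$ from the revealed edges, while a loop of diameter $d$ visits about $d^{5/3}$ edges. The cost of scale $d$ is therefore $d^{-1}d^{5/3}=d^{2/3}$. The difficulty is that $g$ may be concentrated on very unlikely explorations, so every estimate must hold in an arbitrary slit domain.
\end{enumerate}

Deriving a functional inequality from a martingale representation is a classical idea \cite{CHL}, and so is the use of an exploration of an interface to control Boolean functions \cite{SS}. The analysis of the primitive in Section \ref{s.H} follows \cite{Smi,CS,DHN}. What we add is the use of the pathwise error of the observable to construct $Z$.

\medskip\noindent\textbf{A natural but insufficient approach.}
One could try to improve the bounds for a local dynamics and then use \cite{U13,U14}. These theorems compare a full Swendsen--Wang step with the update of a single site or edge. They lose a factor of order $L^2$, and cannot give an exponent below $2$.

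\subsection{Main open question raised by our work.}
\begin{OP}
Determine $z_{\mathrm{SW}}$ for the planar Ising model. In particular, is it zero?
\end{OP}

\subsection{Organization of the paper.}
Section \ref{s.prelim} fixes the notation and states the results that we use. Section \ref{s.rep} constructs $Z$ and proves Theorem \ref{t.planar}. Section \ref{s.main} proves Theorem \ref{t.main}. Section \ref{s.cons} lists some consequences and Section \ref{s.limits} discusses the limits of the method. The appendices contain a martingale inequality and two random walk estimates.

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. Distances on $\Z^2$ are taken in the supremum norm, and edges, faces and corners are identified with their midpoints.

\section{Preliminaries}\label{s.prelim}

\subsection{The Edwards--Sokal coupling.}\label{s.ES}
Consider a finite connected graph embedded in the plane, with weights $p_e\in[0,1]$. Spins $\sigma_x\in\{\pm1\}$ and bonds $\omega_e\in\{0,1\}$ are coupled by
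\[
\P(\sigma,\omega)\propto\prod_{e=xy}\big((1-p_e)\1_{\omega_e=0}+p_e\1_{\omega_e=1}\1_{\sigma_x=\sigma_y}\big).
\]
An edge is \emph{open} if $\omega_e=1$, and \emph{frozen} if $p_e\in\{0,1\}$. Adding frozen closed edges changes nothing, so connectedness is no restriction. Conditioning on the state of an edge amounts to freezing it.

Let $\Pi:L^2(\omega)\to L^2(\sigma)$ be the conditional expectation. The Swendsen--Wang chain acts on spins by $\Pi\Pi^*$ and on bonds by $\Pi^*\Pi$. These operators are nonnegative and have the same nonzero eigenvalues. Hence both have relaxation time \eqref{e.trel}, and the roles of $\sigma$ and $\omega$ in that formula may be exchanged. Fixing one spin to be $+$ does not change the chain on bonds. We also recall that
\[
\thb=\sup_g\frac{\Var(g)}{\sum_e\E[\Var(g\mid\omega_{\ne e})]}.
\]

Let $\chi_e=1$ if the endpoints of $e=xy$ are joined by an open path avoiding $e$, and $\chi_e=0$ otherwise. Given $\omega_{\neq e}$, the edge is open with probability $p_e$ if $\chi_e=1$, and with probability $p_e'=p_e/(2-p_e)$ otherwise. Set $v_e=p_e(1-p_e)$ and
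\begin{equation}\label{e.eta}
\eta_e=\E\big[(\omega_e-p_e)\1_{\sigma_x=\sigma_y}\,\big|\,\omega\big],\qquad \zeta_e=\chi_e(\omega_e-p_e).
\end{equation}
Thus $\eta_e=\omega_e-p_e$, except when $\omega_e=\chi_e=0$, in which case $\eta_e=-p_e/2$. Given $\omega_{\ne e}$, both $\eta_e$ and $\zeta_e$ have mean zero and second moment at most $v_e$.

A \emph{simply connected domain of size $L$} is a set $E$ of edges of $\Z^2$ contained in a box of side $L$. Its edges have the critical weight $p_c=2-\sqrt2$, and the other edges are frozen in one of two ways.
\begin{itemize}
\item \emph{Free boundary conditions:} they are closed, and their duals form a connected graph.
\item \emph{$+$ boundary conditions:} they are open, form a connected graph, and their endpoints have spin $+$.
\end{itemize}
Only finitely many edges are random, so what we prove for finite graphs applies to this setting.

\subsection{Loops and signs.}
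A \emph{corner} $c=(x,f)$ is the angle of a face $f$ at a vertex $x$, between two consecutive edges. We draw it as a smooth arc joining the midpoints of these edges, oriented with $x$ on its left. We arrange that the four arcs at each midpoint meet at right angles. If $e$ has endpoints $x,y$ and faces $f,f'$, suitably named, then its incoming corners are $(x,f),(y,f')$ and its outgoing corners are $(y,f),(x,f')$.

An open edge sends each incoming corner to the outgoing corner on the same side. A closed edge sends it to the outgoing corner at the same endpoint. This partitions the corners into \emph{loops}, which separate open clusters from dual clusters. By Euler's formula, opening $e$ increases the number of loops if and only if $\chi_e=1$.

Choose a continuous square root of the unit tangent vector along each corner $c$, with initial and final values $\lambda_c^-$ and $\lambda_c^+$. A transition $c\to c'$ turns by an angle $\varphi=\pm\pi/2$, and we give it the \emph{sign} $e^{i\varphi/2}\lambda_c^+/\lambda_{c'}^-\in\{\pm1\}$. We use two properties.
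\begin{enumerate}[(S1)]
\item The product of the signs along a loop is $-1$, because the loop turns by $\pm2\pi$.
\item The product of the signs of the four possible transitions at an edge is $-1$. Indeed the four angles add up to zero, the two incoming directions are opposite, and the two outgoing directions are opposite and perpendicular to them.
\end{enumerate}

For a real function $\Psi$ on corners, let $\Psi_e^\inn,\Psi_e^\out\in\R^2$ be its values on the incoming and outgoing corners of $e$. Let $|\Psi|(e)$ be the largest of their absolute values. Let $M_e^1$ and $M_e^0$ be the signed permutation matrices of the open and closed transitions, and put
\[
R_e=\frac{(1-u^2)M_e^1+2uM_e^0}{1+u^2},\qquad u=1-p_e.
\]
Label the incoming corners $i_1,i_2$ in either order, and the outgoing ones so that an open edge sends $i_j$ to $o_j$. By (S2), after multiplying the four coordinates by suitable signs, we have
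\begin{equation}\label{e.coord}
M_e^1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad M_e^0=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
and the sign used for $i_1$ can be prescribed. In particular $R_e$ is orthogonal. For a frozen edge, $R_e=M_e^{\omega_e}$. At the critical point, $R_e=(M_e^1+M_e^0)/\sqrt2$.

\subsection{Two inputs from the critical model.}
The relation $\Psi_e^\out=R_e\Psi_e^\inn$ on the critical square lattice is the propagation equation, which is the real form of s-holomorphicity \cite[Section 3.2]{CS}.

\begin{theorem}[{\cite[Theorem 3.12]{CS}}]\label{t.CS}
Suppose that $\Psi$ satisfies the critical relation at all edges within distance $r\ge1$ of a corner $c$. Suppose that $H(x)-H(f)=\Psi(x,f)^2$ for all corners $(x,f)$ of this box. Then $\Psi(c)^2\lesssim r^{-1}\max|H|$, the maximum being over the box.
\end{theorem}

Consider the critical FK model in the box of radius $d-2$ around an edge. Let $\arm(d)$ be the supremum, over boundary conditions, of the probability that both an open path and a dual path go from within distance $2$ of the edge to distance $d/4$. Set $\arm(d)=1$ for $d\le16$.

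\begin{theorem}[\cite{Wu,DHN}]\label{t.arm}
As $d\to\infty$, we have $\arm(d)\le d^{-1/3+o(1)}$.
\end{theorem}

The two-arm exponent $1/3$ is computed in \cite{Wu}. The boundary conditions change the probability by at most a constant factor, by the mixing property of \cite{DHN}.

\subsection{A martingale inequality.}
The following is a form of the inequalities of Fefferman and Garsia \cite{Gar}. A proof is in Appendix \ref{a.mart}. As usual, a sequence $(a_s)$ is predictable if $a_s$ is $\F_{s-1}$-measurable.

\begin{lemma}\label{l.FG}
Let $(a_s)_{s\le N}$ and $(b_s)_{s\le N}$ be nonnegative predictable sequences on a finite filtered probability space. If $\E[\sum_{t\ge s}b_t^2\mid\F_{s-1}]\le K$ for all $s$, then
\[
\E\Big[\Big(\sum_sa_sb_s\Big)^2\Big]\le8K\,\E\Big[\sum_sa_s^2\Big].
\]
\end{lemma}

\section{Functions of the bonds as sums along loops}\label{s.rep}

In this section the planar graph and its weights are arbitrary.

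\subsection{The pathwise error of the observable.}
Fix a corner, called the \emph{root}, and follow its loop once. If the corner $c$ is on this loop, let $X(c)$ be the product of the signs met between the root and $c$. Otherwise let $X(c)=0$. We give the root the value $1$ as an incoming corner and, in accordance with (S1), the value $-1$ as an outgoing corner. Then $X_e^\out=M_e^{\omega_e}X_e^\inn$ at every edge. Define
\[
\partial_eX=X_e^\out-R_eX_e^\inn .
\]
The part of the loop which precedes its first arrival at $e$ does not depend on $\omega_e$. If the loop never arrives at $e$, then $\partial_eX=0$.

\begin{lemma}\label{l.error}
If the loop arrives at a non-frozen edge $e$, then
\[
\partial_eX=V_e\,\eta_e+W_e\,\zeta_e,
\]
where $V_e,W_e\in\R^2$ have norm at most $3$ and are determined by the loop up to its first arrival at $e$. In particular, $\E[\partial_eX\mid\omega_{\ne e}]=0$.
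\end{lemma}

\begin{proof}
Use the coordinates \eqref{e.coord}, where $i_1$ is the corner of first arrival and $X(i_1)=1$. Away from $e$, two strands join $\{o_1,o_2\}$ to $\{i_1,i_2\}$. The one ending at $i_1$ contains the root.

Suppose that the other strand starts at $o_2$. It forms a separate loop when $e$ is open, so $\chi_e=1$. By (S1) and \eqref{e.coord}, it carries the sign $-1$. When $e$ is closed, the loop of the root goes from $i_1$ to $o_2$ and then to $i_2$, so $X(i_2)=-1$.

Suppose instead that the other strand starts at $o_1$. It forms a separate loop when $e$ is closed, so $\chi_e=0$, and it carries the sign $+1$. When $e$ is open, we get $X(i_2)=1$.

With $u=1-p_e$, we have
\[
(1+u^2)(M_e^1-R_e)=2u^2M_e^1-2uM_e^0,\quad (1+u^2)(M_e^0-R_e)=(u^2-1)M_e^1+(1-u)^2M_e^0 .
\]
The four cases are therefore as follows.
\begin{equation}\label{e.table}
\begin{array}{cc|c|c|c|c}
\chi_e&\omega_e&X_e^\inn&X_e^\out&\eta_e&(1+u^2)\,\partial_eX\\ \hline
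1&1&(1,0)&(1,0)&u&\eta_e\,(2u,-2)\\
1&0&(1,-1)&(1,1)&u-1&\eta_e\,(2u,-2)\\
0&1&(1,1)&(1,1)&u&\eta_e\,(2+2u,2u-2)\\
0&0&(1,0)&(0,1)&(u-1)/2&\eta_e\,(2+2u,2u-2)
\end{array}
\end{equation}
Since $\zeta_e=\chi_e\eta_e$, we may take $V_e=(2+2u,2u-2)/(1+u^2)$ and $W_e=(-2,-2u)/(1+u^2)$.
\end{proof}

The last assertion of the lemma is Smirnov's relation for $\E[X]$.

\subsection{The exploration procedure.}\label{s.explo}
We reveal the non-frozen edges one at a time, in \emph{rounds}. An edge is \emph{known} if it is frozen or already revealed. At the start of a round, we choose as root an incoming corner of an unknown edge, by any deterministic rule. We then follow its loop, and reveal each unknown edge when we arrive at it. The round ends when we return to the root.

Let $e_1,\dots,e_N$ be the edges in the order in which they are revealed, and let $\F_s$ be generated by the first $s$ steps. We write $s\sim t$ if the two steps belong to the same round. The edge $e_s$, the round of step $s$ and its root are $\F_{s-1}$-measurable. Set
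\[
\xi_s=\omega_{e_s}-\P(\omega_{e_s}=1\mid\F_{s-1}).
\]
The conditional probability lies between $p'_{e_s}$ and $p_{e_s}$, so
\begin{equation}\label{e.var}
\E[\xi_s^2\mid\F_{s-1}]\ge v_{e_s}/2 .
\end{equation}

Within a round, with $X$ defined from its root, put
\[
F_s=\E[X\mid\F_s],\qquad G_s=\E[X\mid\F_{s-1},\omega_{e_s}=1]-\E[X\mid\F_{s-1},\omega_{e_s}=0].
\]
Then $G_s$ is predictable, and the martingale increment of $F$ at step $s$ is $G_s\xi_s$. By Lemma \ref{l.error}, both $\Psi=F_s$ and $\Psi=G_s$ satisfy
\begin{equation}\label{e.rel}
\Psi_e^\out=R_e\Psi_e^\inn\ \text{ if $e$ is unknown},\qquad \Psi_e^\out=M_e^{\omega_e}\Psi_e^\inn\ \text{ if $e$ is known}.
\end{equation}
For $F_s$, this refers to the edges known after step $s$. For $G_s$, it refers to the edges known before step $s$, and the edge $e_s$ is excluded. Moreover $G_s$ vanishes on every corner traversed up to the arrival at $e_s$, including the root and the corners of earlier loops.

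\subsection{A Green formula for one step.}
\begin{lemma}\label{l.step}
There are predictable sequences with $|a_s|+|a'_s|\lesssim1$ and $0\le k_s\le v_{e_s}$ such that
\[
\xi_s=a_s\eta_{e_s}+a'_s\zeta_{e_s}-k_s\sum_{t>s,\ t\sim s}\big\langle (G_s)_{e_t}^\out,\partial_{e_t}X\big\rangle .
\]
\end{lemma}

\begin{proof}
Write $G=G_s$. Each corner is incoming once and outgoing once, and $G$ vanishes at the root. Hence
\[
\sum_e\Big(\langle G_e^\out,X_e^\out\rangle-\langle G_e^\inn,X_e^\inn\rangle\Big)=0 .
\]
Use \eqref{e.rel} and the orthogonality of the matrices. A known edge contributes zero. An unknown edge $e\ne e_s$ contributes $\langle G_e^\out,\partial_eX\rangle$, which vanishes unless $e$ is revealed later in the round. The contribution $Y$ of $e_s$ thus satisfies
\begin{equation}\label{e.Y}
Y=-\sum_{t>s,\ t\sim s}\langle G_{e_t}^\out,\partial_{e_t}X\rangle .
\end{equation}
Each unknown edge contributes a term of conditional mean zero, so $\E[Y\mid\F_{s-1}]=0$.

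Now compute $Y$ directly. Write $e=e_s$, $p=p_e$ and $p'=p'_e$, and let
\[
\alpha=\P(\chi_e=0\mid\F_{s-1},\omega_e=1),\qquad \beta=\P(\chi_e=1\mid\F_{s-1},\omega_e=0).
\]
By \eqref{e.table}, $G_e^\inn=(0,\alpha+\beta)$ and $G_e^\out=(1-\beta,\alpha-1)$. So in the four rows of that table, $Y$ takes the values
\[
1-\beta,\qquad 2\alpha,\qquad -2\beta,\qquad \alpha-1 .
\]

Any function of $(\omega_e,\chi_e)$ bounded by $2$ can be written $y+\gamma\chi_e+b\eta_e+b'\zeta_e$ with $|b|+|b'|\lesssim1$. Indeed, for each value of $\chi_e$, the variable $\eta_e$ is centred and its two values differ by at least $1/2$. The coefficient $\gamma$ is the mean of the function when $\chi_e=1$ minus its mean when $\chi_e=0$, computed with the probabilities $p$ and $p'$ respectively. For the function $\omega_e$, this coefficient is $p-p'\in[0,v_e]$. For $Y$, it is
\begin{align*}
\gamma&=p(1-\beta)+2\alpha(1-p)+2\beta p'+(1-\alpha)(1-p')\\
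&=1+(p-p')+\frac{\beta p^2+2\alpha(1-p)^2}{2-p}\ \ge\ 1 .
\end{align*}
Set $k_s=(p-p')/\gamma$. Then $\omega_e-k_sY$ is a predictable constant plus $a_s\eta_e+a'_s\zeta_e$, with bounded coefficients. Taking the expectation given $\F_{s-1}$ identifies the constant as $\P(\omega_e=1\mid\F_{s-1})$. We conclude by \eqref{e.Y}.
\end{proof}

\subsection{A bound on the relaxation time.}
For a predictable sequence $(\theta_s)$, put
\[
S_t=\sum_{s<t,\ s\sim t}v_{e_s}|\theta_s|\,|G_s|(e_t).
\]
Let $\K$ be the smallest constant such that, for every such sequence,
\begin{equation}\label{e.K}
\E\sum_tv_{e_t}S_t^2\le\K\ \E\sum_sv_{e_s}\theta_s^2 .
\end{equation}

\begin{proposition}\label{p.K}
For any rule for choosing the roots, $\max(\trel,\thb)\lesssim1+\K$.
\end{proposition}

\begin{proof}
Let $g$ be a centred function of $\omega$. Each step has two outcomes, so $g=\sum_s\theta_s\xi_s$ with $\theta$ predictable. By \eqref{e.var}, $\E\sum_sv_{e_s}\theta_s^2\le2\Var(g)$. Insert Lemmas \ref{l.step} and \ref{l.error} and collect the terms belonging to each edge. This gives
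\begin{equation}\label{e.rep}
g=\sum_t\big(A_t\eta_{e_t}+B_t\zeta_{e_t}\big),
\end{equation}
where $A$ and $B$ are predictable and $|A_t|+|B_t|\lesssim|\theta_t|+S_t$. Therefore
\begin{equation}\label{e.AB}
\E\sum_tv_{e_t}(A_t^2+B_t^2)\lesssim(1+\K)\Var(g).
\end{equation}
Let $t(e)$ be the step at which $e$ is revealed. The exploration does not look at $e$ before that step, so $A_{t(e)}$ and $B_{t(e)}$ are functions of $\omega_{\ne e}$.

Writing $e_t=x_ty_t$, define
\[
Z_1=\sum_tA_t(\omega_{e_t}-p_{e_t})\1_{\sigma_{x_t}=\sigma_{y_t}},\qquad Z_2=\sum_eB_{t(e)}\zeta_e,\qquad Z=Z_1+Z_2 .
\]
By \eqref{e.eta} and \eqref{e.rep}, $\E[Z\mid\omega]=g$.

Given $\sigma$, the bonds are independent. The terms of $Z_1$ are therefore martingale differences for the filtration $\sigma\vee\F_t$. It follows that $\E[Z_1\mid\sigma]=0$ and $\E Z_1^2\le\E\sum_tv_{e_t}A_t^2$.

On the event $\chi_e=1$, the endpoints of $e$ have the same spin. Hence $\E[\zeta_e\mid\sigma,\omega_{\ne e}]=0$, and $\E[Z_2\mid\sigma]=0$. The terms of $Z_2$ need not be orthogonal. However, $Z_2$ is a function of $\omega$, so that
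\[
Z_2=g-\E[Z_1\mid\omega],\qquad \|Z_2\|_2\le\|g\|_2+\|Z_1\|_2 .
\]
Thus $Z$ satisfies \eqref{e.Z}, and $\E Z^2\lesssim(1+\K)\Var(g)$ by \eqref{e.AB}. Finally,
\[
\Var(g)=\E[gZ]=\E\big[(g-\E[g\mid\sigma])Z\big]\le\E[\Var(g\mid\sigma)]^{1/2}\,\|Z\|_2,
\]
which proves the bound on $\trel$.

For $\thb$, multiply \eqref{e.rep} by $g$ and take expectations. The term belonging to $e$ is centred given $\omega_{\ne e}$, so in that term we may replace the factor $g$ by $g-\E[g\mid\omega_{\ne e}]$. The Cauchy--Schwarz inequality and \eqref{e.AB} then give
\[
\Var(g)^2\lesssim(1+\K)\Var(g)\sum_e\E[\Var(g\mid\omega_{\ne e})].\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t.planar}.}
Fix the index of a round and a corner $c$. The martingale $F_s(c)$ is bounded by $1$. By \eqref{e.var} and the orthogonality of its increments,
\begin{equation}\label{e.QV}
\E\Big[\sum_{t\ge s}v_{e_t}G_t(c)^2\,\Big|\,\F_{s-1}\Big]\le2,
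\end{equation}
where the sum is over the steps of this round. Apply Lemma \ref{l.FG} with $a_s=v_{e_s}^{1/2}|\theta_s|$ and $b_s=v_{e_s}^{1/2}|G_s|(e)$, both set to zero outside the round. For every edge $e$, we get
\[
\E\Big[\Big(\sum_{s\in\text{round}}v_{e_s}|\theta_s|\,|G_s|(e)\Big)^2\Big]\lesssim\E\sum_{s\in\text{round}}v_{e_s}\theta_s^2 .
\]
Multiply by $v_e$, and sum over edges and rounds. This shows $\K\lesssim\sum_ev_e$, and Proposition \ref{p.K} gives the first assertion.

The chain on spins is unchanged if we erase self-loops and merge parallel edges, adding their couplings. What remains is a simple planar graph, which has at most $3n$ edges. This gives the second assertion. \qed

\section{Proof of the main theorem}\label{s.main}

\subsection{Set-up of the proof.}
From now on we work in a critical domain of size $L\ge2$. All the non-frozen edges have the same $v_e$, which we absorb into constants.

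During the exploration, call \emph{marked} the following vertices and faces:
\begin{itemize}
\item the endpoints of the known open edges;
\item the faces on both sides of the known closed edges;
\item the vertex and the face of every corner already traversed.
\end{itemize}
We always choose a root incident to a marked vertex or face. This is possible: as long as unknown edges remain, one of them shares a corner with a known edge. It then has a marked endpoint or face, and we take its incoming corner there.

Let $\D_s$ be the set of frozen edges together with $e_1,\dots,e_s$. It is $\F_{s-1}$-measurable. Every $e_s$ shares a vertex or a face with an earlier known edge. So the vertices incident to $\D_s$ form a connected unbounded set, and so do the faces. Put
\[
\rho_s(z)=1+\dist(z,\D_s),
\]
which is predictable and nonincreasing in $s$.

We fix the index of a round. Until the last line of the proof, all sums over steps are restricted to this round.

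\subsection{The primitive of the square.}\label{s.H}
Let $\kappa=2(\sqrt2-1)$. In the next lemma, the words known and marked refer to the situation after step $s$ for $F_s$, and just before $e_s$ is revealed for $G_s$. In both cases the traversed corners are those up to the arrival at $e_s$.

\begin{lemma}\label{l.H}
Let $\Psi$ be $F_s$ or $G_s$. There is a function $H$ on vertices and faces such that $H(x)-H(f)=\Psi(x,f)^2$ at every corner, with the following properties.
\begin{enumerate}[(i)]
\item On marked vertices and faces, $H=0$ if $\Psi=G_s$, and $H\in\{0,1\}$ if $\Psi=F_s$.
\item Let $x$ be an unmarked vertex, which is not an endpoint of $e_s$ if $\Psi=G_s$. Then
\[
\sum_{e=xy\ \mathrm{unknown}}\big(H(y)-H(x)\big)+\kappa\sum_{e\ni x\ \mathrm{known}}\big(H(f_e)-H(x)\big)\ge0,
\]
where $f_e$ is either face of $e$. The reverse inequality holds at unmarked faces, with the roles of vertices and faces exchanged.
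\end{enumerate}
\end{lemma}

\begin{proof}
The increments of $H$ close up around an edge $e$ exactly when $|\Psi_e^\inn|^2=|\Psi_e^\out|^2$. This follows from \eqref{e.rel}, except at $e_s$ when $\Psi=G_s$. It holds there too, because the differences $|\Psi_e^\inn|^2-|\Psi_e^\out|^2$ sum to zero over all edges. Hence $H$ exists, up to an additive constant.

(i) By \eqref{e.rel}, $H$ takes the same value at the two endpoints of a known open edge, and on the two faces of a known closed edge. By the connectedness assumption on the domain, it is constant on the elements marked before the exploration starts. On the loops of earlier rounds, $\Psi=0$. Consecutive corners share a vertex or a face, each root is incident to a marked element, and each revealed edge has a traversed corner. By induction, $H$ is constant on everything marked before the current round.

On the traversed part of the current loop, $G_s=0$, so the same argument applies to it. There we also have $F_s^2=1$. So for $F_s$, the function $H$ has one value on the faces of this part and that value plus $1$ on its vertices. One of the two is the earlier constant. This proves (i), after normalization.

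(ii) All known edges at $x$ are closed, and no corner at $x$ is the root. Let $y_1,\dots,y_4$ be the values of $\Psi$ on the corners around $x$, in order, multiplied by signs so that the closed transitions between them have sign $+1$. By (S1), this convention forces $y_5=-y_1$.

Consider the edge between the corners $j$ and $j+1$. If it is unknown, then \eqref{e.rel} reads $y_{j+1}=(y_j+y^*)/\sqrt2$, where $\pm y^*$ is the value at its other incoming corner. That corner has the same face as corner $j+1$. The term of this edge in (ii) is therefore
\[
(y^*)^2-y_{j+1}^2=y_j^2+y_{j+1}^2-2\sqrt2\,y_jy_{j+1}.
\]
If the edge is closed, then $y_{j+1}=y_j$, and its term is $-\kappa y_j^2$, which equals the same expression. The total is $2\sum y_j^2-2\sqrt2\sum y_jy_{j+1}$. It is nonnegative, because $\sum y_jy_{j+1}\le\cos(\pi/4)\sum y_j^2$ when $y_5=-y_1$.

The statement for faces follows by exchanging the primal and dual lattices, which exchanges $M_e^1$ and $M_e^0$.
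\end{proof}

We interpret (ii) through a \emph{killed walk} on vertices. From an unmarked vertex, it crosses each unknown edge with weight $1$, and it is killed with weight $\kappa$ for each known edge. It is also killed on reaching a marked vertex. There is a similar walk on faces. Then $H$ is subharmonic for the first walk and superharmonic for the second, with the values at killing given by (i).

\begin{corollary}\label{c.QV}
For every corner $c$, every $r\ge1$ and every $s$,
\[
\E\Big[\sum_{t\ge s}G_t(c)^2\,\1_{\rho_t(c)\ge r}\,\Big|\,\F_{s-1}\Big]\lesssim\frac1r .
\]
\end{corollary}

\begin{proof}
For $\Psi=F_t$, the maximum principle gives $H\le1$ on vertices and $H\ge0$ on faces. Since $H(f)\le H(x)$ at every corner, we have $0\le H\le1$. By Theorem \ref{t.CS}, $F_t(c)^2\lesssim1/\rho_t(c)$. The steps with $\rho_t(c)\ge r$ form a predictable initial segment of the round. The martingale $F_t(c)$, stopped at the end of this segment, therefore has terminal value $O(r^{-1/2})$ whenever the segment is nonempty. Conclude by \eqref{e.var} and the orthogonality of increments.
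\end{proof}

\subsection{The kernel far from the revealed edge.}
The next proposition controls the total influence of all the steps taken in one square on the edges far from this square. It holds whatever the past of the exploration.

Fix a large absolute constant $C_0$, and let $D_0$ be the smallest power of $2$ exceeding $C_0\log L$. Let $Q$ be a dyadic square of side $D\ge D_0$ and centre $z_Q$. Let $\mathcal N(Q)$ be the set of edges $e\in E$ such that
\[
|e-z_Q|\le20D\ \text{ if }D=D_0,\qquad 9D<|e-z_Q|\le20D\ \text{ if }D>D_0.
\]
For $d\ge1$, define the predictable sequence $b_s=b_s(Q,d)\ge0$ by
\[
b_s^2=\1_{e_s\in Q}\sum_{e\in\mathcal N(Q):\ d\le\rho_s(e)<2d}|G_s|(e)^2 .
\]

\begin{proposition}\label{p.far}
For all $Q$, $d$ and $s$,
\[
\E\Big[\sum_{t\ge s}b_t^2\,\Big|\,\F_{s-1}\Big]\lesssim d\,(\log L)^2 .
\]
\end{proposition}

\begin{proof}
If $D=D_0$, sum \eqref{e.QV} over the $O((\log L)^2)$ corners concerned. Assume now that $D>D_0$. Consider a step $t$ with $e_t\in Q$, and let $H$ be the primitive of $G_t^2$ given by Lemma \ref{l.H}.

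For $2D\le r\le3D$, let $\Lay_r$ be the layer of vertices and faces $z$ with $r\le|z-z_Q|\le r+2$, and let $m(r)=\max_{\Lay_r}|H|$. For $z$ beyond this layer, let $h_r(z)$ be the probability that the killed walk from $z$ reaches $\Lay_r$. Lemma \ref{l.H} gives $H\le m(r)h_r$ on vertices and $H\ge-m(r)h_r$ on faces. Also $H(f)\le H(x)$ at every corner. Hence
\begin{equation}\label{e.max}
|H(z)|\le m(r)\max_{|z'-z|\le1}h_r(z')\qquad\text{if }|z-z_Q|\ge r+4 .
\end{equation}

\emph{Step 1: $H$ is controlled by corners far from the known edges.}
Let $k=\lceil12\log_2L\rceil$, $w=\lfloor D/k\rfloor$ and $r_j=2D+jw$ for $0\le j\le k$. By Lemma \ref{l.RW}(i) and \eqref{e.max}, there is an absolute constant $\delta>0$ such that, if $C_0$ is large enough,
\[
|H(z)|\le\tfrac12\,m(r_{j-1})\qquad\text{for all }z\in\Lay_{r_j}\text{ with }\rho_t(z)\le\delta w+2 .
\]
We take $C_0$ so large that also $\delta w\ge10$. Each layer then contains such a point, because $\D_t$ connects $e_t$ to infinity.

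From any other point of $\Lay_{r_j}$, follow a self-avoiding path of corners inside the layer until it first meets such a point. All the corners of this path have $\rho_t\ge\delta w$, and $H$ changes by $\pm G_t(c)^2$ across each of them. Therefore
\[
m(r_j)\le\tfrac12\,m(r_{j-1})+U_{t,j},\qquad U_{t,j}=\sum_{c\text{ in }\Lay_{r_j}}G_t(c)^2\,\1_{\rho_t(c)\ge\delta w}.
\]
Since $|G_t|\le2$ and every point is within distance $O(L)$ of a marked one, $m(r_0)\lesssim L$. Iterating gives
\begin{equation}\label{e.m}
m(r_k)\lesssim L^{-11}+\sum_{j=1}^kU_{t,j}.
\end{equation}

\emph{Step 2: the sum over edges at distance $d$ from the known edges.}
Let $e\in\mathcal N(Q)$ satisfy $d\le\rho_t(e)<2d$. Then $d\le22D$. Apply Theorem \ref{t.CS} in a box of radius $d/30$ around $e$, and then \eqref{e.max} with $r=r_k$. In the box of twice this radius there is no killing, so $h_{r_k}$ obeys the Harnack inequality for simple random walk. We obtain
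\[
|G_t|(e)^2\lesssim\frac{m(r_k)}d\sum_{z:\ |z-e|\le3}h_{r_k}(z).
\]
For bounded $d$, the same bound follows directly from $G_t(x,f)^2=H(x)-H(f)$ and \eqref{e.max}. Sum over $e$ and use Lemma \ref{l.RW}(ii). This gives
\begin{equation}\label{e.b}
b_t^2\lesssim\frac{m(r_k)}d\cdot d^2=d\,m(r_k).
\end{equation}

\emph{Step 3: the sum over steps.}
There are $O(L^2)$ steps, so the term $L^{-11}$ in \eqref{e.m} is negligible. The $k$ layers are deterministic and contain $O(kD)$ corners. By Corollary \ref{c.QV},
\[
\E\Big[\sum_{t\ge s}\sum_{j=1}^kU_{t,j}\,\Big|\,\F_{s-1}\Big]\lesssim\frac{kD}{\delta w}\lesssim k^2 .
\]
Together with \eqref{e.m} and \eqref{e.b}, this proves the proposition.
\end{proof}

\subsection{End of the proof.}
\begin{proof}[Proof of Theorem \ref{t.main}]
We bound the constant $\K$ of \eqref{e.K}. Let $(\theta_s)$ be predictable. For $e\in E$ and $d\in\{1,2,4,\dots\}$, set
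\[
S_{e,d}=\sum_{s:\ d\le\rho_s(e)<2d}|\theta_s|\,|G_s|(e).
\]
Only $O(\log L)$ values of $d$ occur, all at most $2L$. If $e=e_t$ is revealed in the round, then $S_t\le\sum_dS_{e,d}$.

Let $\tau$ be the last step of the round with $\rho_\tau(e)\ge d$. If there is none, then $S_{e,d}=0$. Otherwise $\tau$ is a stopping time and $S_{e,d}$ is $\F_\tau$-measurable. At time $\tau$, all edges within distance $d-2$ of $e$ are unknown. If the loop of the round visits $e$, it joins $e$ to $e_\tau$, and its two sides contain an open path and a dual path from $e$ to distance $d/4$. Given $\F_\tau$, this has probability at most $\arm(d)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e.first}
\E\sum_tS_t^2\lesssim\log L\,\sum_d\arm(d)\sum_e\E S_{e,d}^2 .
\end{equation}

We next split $S_{e,d}$ according to the position of $e_s$. Given $s$ and $e$, let $Q$ be the smallest dyadic square of side $D\ge D_0$ which contains $e_s$ and satisfies $|e-z_Q|\le20D$. If $D>D_0$, then $e$ is at distance more than $10D$ from the centre of the child of $Q$ containing $e_s$. In all cases, $e\in\mathcal N(Q)$. Hence
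\[
S_{e,d}\le\sum_{Q:\ e\in\mathcal N(Q)}S_{e,d,Q},\qquad S_{e,d,Q}=\sum_{\substack{s:\ e_s\in Q\\ d\le\rho_s(e)<2d}}|\theta_s|\,|G_s|(e).
\]
Only $O(\log L)$ sizes $D$ are needed, and for each size, $e$ belongs to $O(1)$ of the sets $\mathcal N(Q)$.

For a fixed $Q$, Minkowski's inequality in $\ell^2(\mathcal N(Q))$ gives
\[
\sum_{e\in\mathcal N(Q)}S_{e,d,Q}^2\le\Big(\sum_{s:\ e_s\in Q}|\theta_s|\,b_s(Q,d)\Big)^2 .
\]
By Lemma \ref{l.FG} and Proposition \ref{p.far}, the expectation of the right side is at most a constant times
\[
d\,(\log L)^2\,\E\sum_{s:\ e_s\in Q}\theta_s^2 .
\]
The squares of a given size partition the steps. We lose one factor $\log L$ in the Cauchy--Schwarz inequality over $Q$, and one in the sum over sizes. Thus
\begin{equation}\label{e.second}
\sum_e\E S_{e,d}^2\lesssim d\,(\log L)^4\,\E\sum_s\theta_s^2 .
\end{equation}

Insert \eqref{e.second} in \eqref{e.first} and sum over rounds. By Theorem \ref{t.arm},
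\[
\K\lesssim(\log L)^5\sum_{d=2^j\le2L}d\,\arm(d)\le L^{2/3+o(1)} .
\]
Proposition \ref{p.K} concludes the proof.
\end{proof}

\section{Some consequences}\label{s.cons}

\begin{corollary}
In the setting of Theorem \ref{t.main}, the following hold.
\begin{enumerate}[(i)]
\item Every function $f$ of the spins satisfies $\E[\Var(f\mid\omega)]\ge L^{-2/3-o(1)}\Var(f)$. The same holds with the roles of spins and bonds exchanged.
\item Along the stationary Swendsen--Wang chain, the autocorrelation of any observable after $n$ steps is at most $\exp(-nL^{-2/3-o(1)})$.
\item From any initial configuration, the chain mixes in total variation in at most $L^{8/3+o(1)}$ steps.
\item In a box of side $L$, the relaxation time of Glauber dynamics, counted in sweeps, exceeds $\trel$ by a factor of at least $L^{13/12-o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (i) restates \eqref{e.trel}. Item (ii) follows from the spectral theorem, the transition operator being nonnegative. For (iii), every spin configuration has probability at least $e^{-CL^2}$, and a reversible chain with nonnegative spectrum mixes in time $O(\trel\log(1/\min\P))$. Item (iv) follows from the lower bound $cL^{7/4}$ of \cite{LS}.
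\end{proof}

The comparison in (iv) is fair in terms of computation, since a Swendsen--Wang step and a sweep both take $O(L^2)$ operations. The argument for (iii), combined with Theorem \ref{t.planar}, gives mixing in $O(n^2)$ steps on simple planar graphs with bounded couplings.

\section{Scope and limits of the method}\label{s.limits}

The exact value of the two-arm exponent enters only in the last line of the proof. The bound $\arm(d)\le Cd^{-c}$, which follows from crossing estimates, would already give $z_{\mathrm{SW}}<1$.

The variable $Z$ charges each martingale increment to the edges of a single loop. A macroscopic loop occupies a fraction $L^{-1/3}$ of the domain, and we expect that a smaller exponent requires spreading $Z$ over the other edges as well. We have not proved that the present construction cannot do better.

Planarity is used in (S1), and the cluster weight $q=2$ in Lemma \ref{l.error}. Our results therefore do not cover the torus, higher dimensions or Potts models. They also do not settle the questions on scaling limits posed in \cite{CGS}.

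\appendix

\section{Proof of the martingale inequality}\label{a.mart}

\begin{proof}[Proof of Lemma \ref{l.FG}]
Write $\E_s=\E[\,\cdot\mid\F_{s-1}]$ and $q=(\sum_ta_t^2)^{1/2}$. Fix $s$, and let $q_t=(\sum_{s\le j\le t}a_j^2)^{1/2}$, with $q_{s-1}=0$. With the convention $0/0=0$, we have
\[
\sum_{t\ge s}\frac{a_t^2}{q_t}\le2\sum_{t\ge s}(q_t-q_{t-1})\le2q .
\]
Since $(q_t)$ is predictable, we also have
\[
\E_s\sum_{t\ge s}q_tb_t^2=\E_s\sum_{j\ge s}(q_j-q_{j-1})\,\E_j\sum_{t\ge j}b_t^2\le K\,\E_sq .
\]
The Cauchy--Schwarz inequality gives $\E_s\sum_{t\ge s}a_tb_t\le\sqrt{2K}\,\E_sq$. Now let $A=\sum_ta_tb_t$. Then
\[
\E A^2\le2\,\E\sum_sa_sb_s\,\E_s\sum_{t\ge s}a_tb_t\le2\sqrt{2K}\,\E[Aq]\le2\sqrt{2K}\,\|A\|_2\|q\|_2,
\]
which is the claim.
\end{proof}

\section{Two estimates on the killed walk}

We use the notation of the proof of Proposition \ref{p.far}. In particular $e_t\in Q$ and $2D\le r\le3D$.

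\begin{lemma}\label{l.RW}
There are absolute constants $c,C>0$ such that the following hold, both for vertices and for faces.
\begin{enumerate}[(i)]
\item If $z$ lies beyond $\Lay_r$, at distance at least $\ell$ from it, then $h_r(z)\le C(\rho_t(z)/\ell)^c$.
\item For $d\ge1$, the sum of $h_r(z)$ over all $z$ with $|z-z_Q|\ge8D$ and $\rho_t(z)\le d$ is at most $Cd^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat vertices; the proof for faces is the same. Beyond $\Lay_r$, the killed walk moves as a simple random walk until it reaches a vertex incident to $\D_t$. It is then killed with probability bounded below. Recall that these vertices form a connected unbounded set.

(i) This set crosses every dyadic annulus around $z$ between the radii $2\rho_t(z)$ and $\ell/2$. Before leaving such an annulus, a simple random walk started in its middle makes a circuit around it with probability bounded below, and then it meets the set. The strong Markov property gives the bound.

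(ii) Let $A$ be the set of points in the sum. By the same circuit argument, a walk started in $A$ is killed or reaches $\Lay_r$ within $O(d^2)$ steps with probability bounded below. So from any starting point, the expected number of visits to $A$ before one of these two events is $O(d^2)$.

The killed walk is reversible for weights bounded above and below. Reversing each path from $A$ to $\Lay_r$, we get
\begin{align*}
\sum_{z\in A}h_r(z)&\lesssim\sum_{x\in\Lay_r}\E_x\big[\text{number of visits to $A$ before killing or return to }\Lay_r\big]\\
&\lesssim d^2\sum_{x\in\Lay_r}\P_x\big(\text{reach distance $8D$ from $z_Q$ before killing or return to }\Lay_r\big).
\end{align*}
The last sum only increases if we suppress the killing. It is then at most a constant times the effective conductance across an annulus of bounded aspect ratio, in a subgraph of $\Z^2$. By Rayleigh's monotonicity principle, this conductance is $O(1)$.
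\end{proof}

\end{document}
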